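\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\lk}{\mathrm{lk}}

\begin{document}
\title[Reeb orbits of Maslov index three]{Reeb orbits of Maslov index three
on boundaries of convex bodies in $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C\subset\R^4$ be a compact convex body with smooth boundary $\Sigma$.
We show that a periodic Reeb orbit on $\Sigma$ of Maslov index at most $3$ is
unknotted, bounds an embedded symplectic disc in $C$ and has self-linking
number $-1$. No condition on the curvature of $\Sigma$ is needed. The result
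applies to all orbits of rotation number less than $2$, and this bound is optimal.
We also show that the statement fails for dynamically convex hypersurfaces, even
$C^1$-close to the round sphere.
\end{abstract}
\maketitle

\section{Introduction}

Identify $\R^4$ with $\C^2$ and write $J$ for multiplication by $i$. The standard
\emph{symplectic form} $\omega_0=\langle J\cdot,\cdot\rangle$ has the primitive
$(\lambda_0)_x=\frac12\omega_0(x,\cdot)$. Let $C$ be a compact domain whose smooth
boundary $\Sigma$ is transverse to the rays from the origin. Then
$\lambda=\lambda_0\vert\Sigma$ is a contact form, and we put $\xi=\ker\lambda$.
Unless stated otherwise, a periodic orbit $\gamma$ of its Reeb flow is traversed
once. It is then a transverse knot and has a \emph{self-linking number}
$\lk(\gamma)$. Its period is its \emph{action}, and $\gamma$ is \emph{minimal} if
no periodic orbit has smaller action.

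In a global trivialization of $\xi$, the linearized flow along $\gamma$ is a path
in $SL(2,\R)$. The numbers of turns which nonzero vectors make during one period
fill a compact interval $I$ of length less than $\frac12$. The \emph{Maslov index}
(or Conley--Zehnder index) of $\gamma$ is
\[
\mu(\gamma)=\begin{cases}2k+1&\text{if } I\subset(k,k+1],\\
2k&\text{if }\min I\le k<\max I\end{cases}\qquad(k\in\Z).
\]
For degenerate orbits this is the lower semicontinuous extension. The
\emph{rotation number} $\rho(\gamma)\in I$ is the asymptotic number of turns per
period. Note that $\rho<2$ implies $\mu\le3$, and that $\mu=4$ implies $\rho=2$.
The hypersurface $\Sigma$ is \emph{dynamically convex} if all periodic orbits and
their iterates have index at least $3$. By Hofer, Wysocki and Zehnder
\cite[Theorem 3.4]{HWZ}, this holds if the principal curvatures of $\Sigma$ are
positive. In that case minimal orbits have index $3$ \cite{Ek}.

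Hainz and Hamenst\"adt \cite[Theorem 2]{HH} considered strictly convex
hypersurfaces whose principal curvatures $a\ge b\ge c$ satisfy $a\le b+c$. They
proved that an orbit of index $3$ bounds an embedded symplectic disc in $C$ and has
self-linking number $-1$. Hainz \cite{Ha} showed that it is unknotted. Abbondandolo,
Edtmair and Kang \cite{AEK} removed the pinching condition for \emph{minimal} orbits,
using Floer homology and pseudoholomorphic planes. They proved that if the principal
curvatures are positive, then every minimal orbit is unknotted with self-linking
number $-1$, and that on an arbitrary smooth convex body at least one minimal orbit is.
Chaidez and Tanny \cite{CT} found a simpler proof of the first statement for
centrally symmetric bodies. Our main result contains all of these statements.

\begin{theorem}\label{thm1}
Let $C\subset\R^4$ be a compact convex body with smooth boundary $\Sigma$. Let
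$\gamma$ be a periodic Reeb orbit on $\Sigma$ which has Maslov index at most $3$ or
is minimal. Then $\gamma$ is unknotted, it bounds an embedded symplectic disc in
$C$, and $\lk(\gamma)=-1$.
\end{theorem}

The disc is a union of chords of $\gamma$, that is, a \emph{linear filling} in the
sense of \cite{HH}. If the principal curvatures are positive, then every linear
filling of $\gamma$ turns out to be embedded.

Hryniewicz \cite[Theorem 1.7]{Hr} proved that on a dynamically convex hypersurface,
an orbit bounds a disc-like global surface of section if and only if it is
unknotted with self-linking number $-1$. This gives the following.

\begin{cor}
If the principal curvatures of $\Sigma$ are positive, then every periodic Reeb orbit
of Maslov index $3$ bounds a disc-like global surface of section.
\end{cor}

Our second result shows that the bound $\rho<2$ cannot be raised. Take $p=2$ in the
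following statement.

\begin{theorem}\label{thm2}
Let $2\le p<q$ be coprime and let $0<\epsilon<1$. There is a compact convex body
whose boundary is smooth, has positive principal curvatures, and carries a periodic
Reeb orbit $\gamma$ which is a $(p,q)$-torus knot with $\mu(\gamma)=2p+1$ and
$\rho(\gamma)<p+\epsilon$.
\end{theorem}

So Theorem \ref{thm1} fails for index $5$. We do not know whether it holds for
index $4$, which can only occur at the threshold $\rho=2$. For this index and
positive principal curvatures we prove that $\lk(\gamma)\equiv-1\pmod 4$
(Proposition \ref{four}).

Convexity cannot be weakened to dynamical convexity.

\begin{theorem}\label{thm3}
Every $C^1$-neighborhood of the round sphere $S^3$ contains a smooth dynamically
convex hypersurface with a knotted periodic Reeb orbit of Maslov index $3$. The
compact domain which it bounds is not symplectomorphic to a convex body.
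\end{theorem}

The first dynamically convex domains which are not symplectomorphic to convex ones
were found by Chaidez and Edtmair \cite{CE}. Their obstruction is the Ruelle
invariant, whereas ours is carried by a single orbit.

The proofs use no pseudoholomorphic curves. In Section 2 we rescale the velocity of
an orbit by a function and compare the action of the resulting curve with the Maslov
index. This is a form of the duality of Clarke \cite{Cl} and Ekeland \cite{Ek}.
Haim-Kislev \cite{HK} used a discrete version of the same quadratic form to compute
capacities of polytopes. In Section 3 we show that two crossing chords with unlinked
endpoints produce a rescaling of too large action, and we deduce Theorem \ref{thm1}.
The idea of detecting knottedness by secants goes back to Pannwitz \cite{Pa}.
Section 4 contains the examples for Theorems \ref{thm2} and \ref{thm3}.

\section{The action of rescaled orbits}

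In this section and the next, $C$ is a compact convex body with smooth boundary
$\Sigma$ and with the origin in its interior, and $\gamma:\R/T\Z\to\Sigma$ is a
periodic Reeb orbit. Our goal here is Proposition \ref{key}. It is the only
consequence of the hypotheses of Theorem \ref{thm1} which is used later.

Let $H$ be the convex function which is positively homogeneous of degree two and
equals $1$ on $\Sigma$. The Reeb field is $J\nabla H$. Let $S(t)\ge0$ be the Hessian
of $H$ at $\gamma(t)$. By homogeneity,
\begin{equation}\label{basic}
\gamma'=JS\gamma,\qquad\gamma''=JS\gamma',\qquad\omega_0(\gamma,\gamma')=2 .
\end{equation}

\begin{lemma}\label{convex}
For $o\in C$ we have $\omega_0(\gamma(t)-o,\gamma'(t))\ge0$, with strict inequality
if $o$ is an interior point. If $\gamma'(s)\ne\gamma'(t)$, then the inequality is
also strict for $o=\gamma(s)$, and the open chord from $\gamma(s)$ to $\gamma(t)$
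lies in the interior of $C$.
\end{lemma}
\begin{proof}
The expression equals $\langle\gamma(t)-o,\nabla H(\gamma(t))\rangle$. It is
nonnegative, and it vanishes only if $o$ lies in the tangent hyperplane at
$\gamma(t)$. If it vanishes for $o=\gamma(s)$, or if the open chord meets $\Sigma$,
then $\gamma(s)$ and $\gamma(t)$ have a common supporting hyperplane. The supporting
hyperplane at $x\in\Sigma$ is $\{\langle\cdot,\nabla H(x)\rangle=2\}$, and this set
determines $\nabla H(x)$. Hence $\gamma'(s)=\gamma'(t)$.
\end{proof}

\begin{definition}
Let $V$ be the space of bounded measurable functions $f:\R/T\Z\to\R$ with
$\int f\gamma'\,dt=0$, and let $V_0\subset V$ be the subspace where $\int f\,dt=0$.
For $f\in V$, the \emph{rescaled orbit} $\eta_f$ is the closed curve with
$\eta_f'=f\gamma'$, which is unique up to translation. Its action is
\[
\A(f)=\int_{\eta_f}\lambda_0=\frac12\int_0^T\omega_0(\eta_f,\eta_f')\,dt .
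\]
\end{definition}

The quadratic form $\A$ has the symmetric bilinear form
$\A(f_1,f_2)=\frac12\int\omega_0(\eta_{f_1},\eta_{f_2}')$. By \eqref{basic} we have
$\A(1,f)=\int f$. Therefore
\begin{equation}\label{expand}
\A(1+\epsilon f)=T+\epsilon^2\A(f)\qquad(f\in V_0).
\end{equation}

\begin{lemma}\label{index}
Assume that the matrices $S(t)$ have no common nonzero null vector. Then every
subspace of $V_0$ on which $\A$ is positive definite has dimension at most
$\mu(\gamma)-3$.
\end{lemma}
\begin{proof}
Let $\iota(\kappa)$ be the lower semicontinuous Conley--Zehnder index of the system
$\zeta'=\kappa JS\zeta$ on $[0,T]$. Let $\nu(\kappa)$ be the dimension of its space
of $T$-periodic solutions. The index is given by the spectral flow of the operators
$-J\frac{d}{dt}-\kappa S$ \cite{RS}. The crossing form
$\int\langle S\zeta,\zeta\rangle$ is definite on each kernel, because a solution
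with $S\zeta\equiv0$ is constant and hence zero. Since $\iota(0)=-2$ and $\nu(0)=4$,
we obtain $\iota(1)=2+\sum_{0<\kappa<1}\nu(\kappa)$.

For $\kappa=1$, both $\gamma$ and $\gamma'$ are solutions, and the
$\omega_0$-complement of their span is $\xi$. The symplectic frame formed by
$\gamma$, $\frac12\gamma'$ and a global frame of $\xi$ extends over the simply
connected hypersurface $\Sigma$. In this frame the system is the direct sum of a
constant path in $SL(2,\R)$, which has index $-1$, and the linearized Reeb flow.
Thus $\iota(1)=\mu(\gamma)-1$, and
\begin{equation}\label{count}
\sum_{0<\kappa<1}\nu(\kappa)=\mu(\gamma)-3 .
\end{equation}

Let $E$ be the Hilbert space of all $y\in L^2(\R/T\Z,\R^4)$ with $\int S^{1/2}y=0$.
For $y\in E$ let $\zeta_y$ be the primitive of $JS^{1/2}y$ of mean zero. The
quadratic form
\[
b(y)=\int\omega_0(\zeta_y,\zeta_y')=\int\langle S^{1/2}\zeta_y,y\rangle
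\]
is compact. Let $y$ be an eigenvector of $b$ with eigenvalue $1/\kappa>1$. Then
$y-\kappa S^{1/2}\zeta_y$ lies in $E^\perp=\{S^{1/2}c\mid c\in\R^4\}$. Hence
$y=\kappa S^{1/2}(\zeta_y+c)$ for some $c$, and $\zeta_y+c$ is a periodic solution
of $\zeta'=\kappa JS\zeta$ which determines $y$. By \eqref{count}, a subspace of $E$
on which $b(y)-\Vert y\Vert^2$ is positive definite has dimension at most
$\mu(\gamma)-3$.

Now let $f\in V_0$ and let $g$ be its periodic primitive of mean zero. The closed
curve $\zeta=\eta_f-g\gamma'$ satisfies $\zeta'=-g\gamma''=JS^{1/2}y$ for
$y=-gS^{1/2}\gamma'$. Thus $y\in E$ and
$\Vert y\Vert^2=\int g^2\omega_0(\gamma',\gamma'')$. Integration by parts gives
\[
b(y)=-\int g\,\omega_0(\eta_f,\gamma'')+\int g^2\omega_0(\gamma',\gamma'')
=2\A(f)+\Vert y\Vert^2 .
\]
Since $y$ depends linearly on $f$, the lemma follows.
\end{proof}

If some principal curvatures vanish, the hypothesis of Lemma \ref{index} may fail.
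In that case no assumption on the index is needed.

\begin{lemma}\label{flat}
If $S(t)e=0$ for some $e\ne0$ and all $t$, then $\A\le0$ on $V_0$.
\end{lemma}
\begin{proof}
We have $\omega_0(e,\gamma')=\langle e,S\gamma\rangle=0$. So $\gamma-\gamma(0)$ lies
in the hyperplane $W=\ker\omega_0(e,\cdot)$. Let $c$ be its projection to the
symplectic plane $W/\R e$. If $c'(t)=0$, then $\gamma'(t)\in\R e$, and
$\omega_0(\gamma(t)-\gamma(s),\gamma'(t))=0$ for all $s$. By Lemma \ref{convex},
$\gamma'$ would then be constant, which is impossible. Thus $c$ is an immersion.

By the same lemma, the convex hull $K$ of $c$ lies to the left of every tangent line
of $c$. The set $K$ has interior points since $\A(1)=T>0$. Hence $c$ is a positively
oriented covering of $\partial K$, of some degree $k\ge1$. Let $\sigma$ generate its
deck group, and write $\gamma(\sigma t)-\gamma(t)=u(t)e$. Then
$\sum_{j=0}^{k-1}u(\sigma^jt)=0$, so $u$ has a zero. Since $\gamma$ is embedded,
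this forces $k=1$.

For $f\in V_0$ and small $\epsilon$, the function $1+\epsilon f$ is positive. The
projection of $\eta_{1+\epsilon f}$ is therefore a convex curve which is traversed
once. It encloses the area $\A(1+\epsilon f)$, and its mixed area with $K$ is
$\A(1,1+\epsilon f)=T$. Minkowski's inequality for mixed areas gives
$T^2\ge T\A(1+\epsilon f)$. Now apply \eqref{expand}.
\end{proof}

We also need rescalings with point masses. Let $f=f_0+\sum_jm_j\delta_{t_j}$, where
$f_0$ is bounded, the sum is finite, and
$\int f_0\gamma'+\sum_jm_j\gamma'(t_j)=0$. Let $\eta_f$ be the closed curve which has
velocity $f_0\gamma'$ and which traverses the straight segment $m_j\gamma'(t_j)$ at
time $t_j$. We call such an $f$ \emph{closed}, write $\A(f)$ for the action of
$\eta_f$, and call $\int f_0+\sum_jm_j$ the \emph{mass} of $f$.

\begin{proposition}\label{key}
If $\mu(\gamma)\le3$ or if $\gamma$ is minimal, then
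\begin{equation}\label{star}
\A(f)\le0\quad\text{for every closed $f$ of mass zero.}\tag{$*$}
\end{equation}
\end{proposition}
\begin{proof}
First let $f\in V_0$. If $\mu(\gamma)\le3$, apply Lemma \ref{index} or Lemma
\ref{flat}. If $\gamma$ is minimal, we use Clarke's dual action principle (see
\cite{Cl} and \cite[Section 2]{HK}). It states that every closed Lipschitz curve
$\eta$ satisfies
\[
\int_\eta\lambda_0\le\frac1{4T}\Bigl(\int h_C(-J\eta')\,dt\Bigr)^2,
\]
where $h_C$ is the support function of $C$ and $T$ is the minimal action. Since
$h_C(-J\gamma')=2$, this gives $\A(1+\epsilon f)\le T$ for small $\epsilon$. So
$\A(f)\le0$ by \eqref{expand}.

For general $f$, replace each $\delta_{t_j}$ by
$\epsilon^{-1}\mathbf 1_{[t_j,t_j+\epsilon]}$. The resulting curve fails to close by
a vector of size $O(\epsilon)$ in the span of the vectors $\gamma'(t)$. Adding a
function of size $O(\epsilon)$ closes it, and subtracting a constant of size
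$O(\epsilon)$ then gives an element of $V_0$. As $\epsilon\to0$, the corresponding
curves have bounded length and converge uniformly to $\eta_f$ after
reparametrization. Hence their actions converge to $\A(f)$.
\end{proof}

\section{Chords of periodic Reeb orbits}

In this section we derive Theorem \ref{thm1} from \eqref{star}. A two-dimensional
space of closed rescalings always contains a nonzero element of mass zero. Thus
\eqref{star} excludes that $\A$ is positive definite on such a space.

We compute actions with the following formula. Fix $o\in\R^4$ and put $q=\gamma-o$.
If $\eta=xq+k$ on $[s,t]$ with constants $x\in\R$ and $k\in\R^4$, then
\begin{equation}\label{piece}
\int_{\eta\vert[s,t]}\lambda_0=\frac{x^2}2\int_s^t\omega_0(q,\gamma')
+\frac x2\,\omega_0\bigl(k,q(t)-q(s)\bigr).
\end{equation}

\begin{lemma}\label{cross}
Let $t_1<t_2<t_3<t_4<t_1+T$. Assume that the chords $[\gamma(t_1),\gamma(t_2)]$ and
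$[\gamma(t_3),\gamma(t_4)]$ meet in an interior point $o$ of $C$. Then there is a
linear map $\R^2\to V$, $(x,y)\mapsto f_{x,y}$, with $f_{1,1}=1$ and
$\A(f_{x,y})>0$ for $(x,y)\ne0$. The function $f_{x,y}$ equals $x$ on $[t_2,t_3]$
and $y$ on $[t_4,t_1+T]$.
\end{lemma}
\begin{proof}
For $q=\gamma-o$ we have $q(t_2)=-cq(t_1)$ and $q(t_4)=-c'q(t_3)$ with $c,c'>0$. On
the two remaining intervals put
\[
f_{x,y}=\frac{cx+y}{1+c}\ \text{ on }(t_1,t_2),\qquad
f_{x,y}=\frac{x+c'y}{1+c'}\ \text{ on }(t_3,t_4).
\]
The integrals of $f_{x,y}\gamma'$ over these intervals are $xq(t_2)-yq(t_1)$ and
$yq(t_4)-xq(t_3)$. So there is a closed curve $\eta$ with $\eta'=f_{x,y}\gamma'$
which equals $xq$ on $[t_2,t_3]$ and $yq$ on $[t_4,t_1+T]$.

On $[t_1,t_2]$, the constant $k$ in \eqref{piece} and the vector $q(t_2)-q(t_1)$ are
both multiples of $q(t_1)$. On $[t_3,t_4]$, the corresponding vectors are multiples
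of $q(t_3)$. Hence the last term of \eqref{piece} vanishes on all four intervals, and
\[
\A(f_{x,y})=\frac12\int_0^Tf_{x,y}^2\,\omega_0(\gamma-o,\gamma')\,dt .
\]
By Lemma \ref{convex} this is positive for $(x,y)\ne0$.
\end{proof}

Let $U\subset\R/T\Z$ be the open set on which
$\omega_0(\gamma',\gamma'')=\langle S\gamma',\gamma'\rangle$ is positive. Outside of
$U$ we have $S\gamma'=0$ and hence $\gamma''=0$, so $U$ is not empty. If the
principal curvatures of $\Sigma$ are positive, then $U$ is the whole circle, and the
conclusion of the next lemma holds for every orbit by strict convexity.

\begin{lemma}\label{good}
Assume \eqref{star}. If $t\in U$ and $s\ne t$, then $\gamma'(s)\ne\gamma'(t)$.
\end{lemma}
\begin{proof}
Suppose that $t=0$ and $\gamma'(s)=\gamma'(0)=v$ for some $0<s<T$. Then
$\delta_0-\delta_s$ is closed and has mass zero. Adding $x(\delta_0-\delta_s)$ to
$f\in V_0$ translates an arc of $\eta_f$ by $xv$, and
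\[
\A\bigl(f+x(\delta_0-\delta_s)\bigr)=\A(f)+x\int_0^sf\,\omega_0(v,\gamma') .
\]
By \eqref{star} the last integral vanishes for all $f\in V_0$. It also vanishes for
$f=1$, because $\omega_0(\gamma(0),v)=\omega_0(\gamma(s),v)=2$. So it vanishes on
$V$, and there is some $c\in\R^4$ with
$\mathbf 1_{[0,s]}\,\omega_0(v,\gamma')=\omega_0(c,\gamma')$. The right hand side is
smooth. At $0$, the left hand side has left derivative zero and right derivative
$\omega_0(\gamma'(0),\gamma''(0))>0$. This is a contradiction.
\end{proof}

We now recall the linear fillings of \cite[Lemma 4.1]{HH}, in a form which does not
require strict convexity. Let $\beta:\R/2\pi\Z\to\R/T\Z$ be an orientation
preserving diffeomorphism and put $c=\gamma\circ\beta$. A smooth even
$2\pi$-periodic function of $u$ is a smooth function of $\cos u$. Hence
\[
P(\cos u)=\frac{c(u)+c(-u)}2,\qquad Q(\cos u)=\frac{c(u)-c(-u)}{2\sin u}
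\]
define smooth maps $P,Q:[-1,1]\to\R^4$. The \emph{linear filling} determined by
$\beta$ is the map $F_\beta(x,y)=P(x)+yQ(x)$ of the closed unit disc $D$ into $C$.
It sends $(\cos u,\sin u)$ to $c(u)$, and it maps the segment $\{x=\cos u\}$ onto
the chord $[c(-u),c(u)]$.

\begin{lemma}\label{filling}
Assume that $\beta([-\pi,0])\subset U$ and that the conclusion of Lemma \ref{good}
holds. Then $F=F_\beta$ is a symplectic immersion with $F^{-1}(\Sigma)=\partial D$
which is transverse to $\Sigma$. If \eqref{star} holds, then $F$ is an embedding.
\end{lemma}
\begin{proof}
Each of the chords has an endpoint whose parameter lies in $U$. By Lemma
\ref{convex}, the open chords lie in the interior of $C$. Since
$c'(u)=-\sin u\,F_x+\cos u\,F_y$ and $F_y=Q$, at the point $(\cos u,\sin u)$ we have
\[
\omega_0(F_x,F_y)=\frac{\omega_0(c(u)-c(-u),c'(u))}{2\sin^2u}.
\]
For $u\notin\pi\Z$ this is positive by Lemma \ref{convex}. For $u\in\pi\Z$ its limit
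is $\omega_0(c'(u),c''(u))>0$. The function $\omega_0(F_x,F_y)$ is affine in $y$, so
it is positive on all of $D$. A symplectic plane which contains $\gamma'$ is not
tangent to $\Sigma$, and this gives transversality.

A double point of $F$ is an interior point of $C$ which lies on two chords
$[c(-u),c(u)]$ and $[c(u'),c(-u')]$ with $0<u<u'<\pi$. The parameters
$\beta(-u),\beta(u),\beta(u'),\beta(-u')$ are in the cyclic order required in Lemma
\ref{cross}. So \eqref{star} excludes double points.
\end{proof}

By \cite[Corollary 3.6]{HH}, a symplectic immersion $F$ with the properties in Lemma
\ref{filling} satisfies
\begin{equation}\label{lk}
\lk(\gamma)=2\,\mathrm{tan}(F)-1,
\end{equation}
where $\mathrm{tan}(F)$ is the algebraic number of its double points.

On a dynamically convex hypersurface, an orbit which bounds an embedded symplectic
disc is unknotted, by a theorem of Hryniewicz, Salom\~ao and Siefring
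\cite[Theorem 1.1]{HSS}. Our $\Sigma$ need not be dynamically convex, and we give a
direct argument instead. It shows that the projection of $\gamma$ from one of its
tangent lines is a descending diagram.

\begin{proposition}\label{unknot}
If \eqref{star} holds, then $\gamma$ is unknotted.
\end{proposition}
\begin{proof}
Assume that $0\in U$. Put $v=\gamma'(0)$, $q=\gamma-\gamma(0)$ and
$h(t)=\omega_0(v,q(t))$. By Lemmas \ref{convex} and \ref{good}, the functions $h$
and $\omega_0(q,\gamma')$ are positive on $(0,T)$. Moreover $h(0)=h'(0)=0$ and
$h''(0)>0$. The curve $\hat q=q/h$ lies in the affine hyperplane
$\Pi=\{\omega_0(v,\cdot)=1\}$.

We first check that $\hat q$ represents the knot type of $\gamma$. Since $h$ is at
least a positive multiple of $\vert q\vert^2$, there is a round ball $B$ which
contains $\gamma$ and is tangent to $\Sigma$ at $\gamma(0)$. The convex body
$C'=C\cap B$ has $\gamma$ on its boundary. Radial projection from an interior point
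of $C'$ is a homeomorphism $\Sigma\to\partial C'$ which fixes $\gamma$. Projection
from $\gamma(0)$ is a homeomorphism from $\partial C'-\{\gamma(0)\}$ onto $\Pi$. So
$(\Sigma,\gamma)$ is homeomorphic to the one-point compactification of
$(\Pi,\hat q)$.

Choose $n\in\Pi$ and write $\hat q=n+Xv+Z$, where $X(t)\in\R$ and $Z(t)$ lies in the
$\omega_0$-complement of $v$ and $n$. We have
$0<\omega_0(\hat q,\hat q')=-X'+\omega_0(Z,Z')$, and so
\begin{equation}\label{down1}
Z'(t)=0\ \Longrightarrow\ X'(t)<0 .
\end{equation}
We claim that for $0<s<t<T$,
\begin{equation}\label{down2}
Z(s)=Z(t)\ \Longrightarrow\ X(s)>X(t).
\end{equation}
Otherwise $\hat q(t)-\hat q(s)=mv$ with $m\ge0$. For $(x,y)\in\R^2$ let
\[
f_0=y+\frac x{h(s)}\mathbf 1_{[0,s]}+\frac x{h(t)}\mathbf 1_{[t,T]},\qquad
f=f_0+xm\,\delta_T .
\]
The curve $\eta_f$ which starts at the origin equals $f_0q+k$, where $k=0$ on
$[0,s]$, $k=x\hat q(s)$ on $[s,t]$ and $k=-xmv$ on $[t,T]$. Its final segment leads
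radially from $-xmv$ back to the origin. So $f$ is closed, and this segment does not
contribute to the action. The last term of \eqref{piece} equals
$-\frac12xym\,h(t)$ on $[s,t]$ and $\frac12xm(y\,h(t)+x)$ on $[t,T]$. Therefore
\[
\A(f)=\frac12\int_0^Tf_0^2\,\omega_0(q,\gamma')\,dt+\frac m2x^2 .
\]
This is positive for $(x,y)\ne0$, which contradicts \eqref{star}. The claim follows.

Since $X=\omega_0(q,n)/h$, the function $tX(t)$ extends smoothly over $t=0$ with a
positive value. Hence $X'<0$ near both ends of $(0,T)$, and $X$ tends to $+\infty$
at $0$ and to $-\infty$ at $T$. Choose a function $X_1$ on $(0,T)$ with $X_1'<0$
which agrees with $X$ near the ends. By \eqref{down1} and \eqref{down2}, the curves
$((1-\tau)X+\tau X_1,Z)$, $\tau\in[0,1]$, form a compactly supported isotopy of
proper embeddings. The last of them is a graph over the $X$-axis and hence is
unknotted.
\end{proof}

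\begin{proof}[Proof of Theorem \ref{thm1}]
Proposition \ref{key} gives \eqref{star}. Since $U$ is open and not empty, there is
some $\beta$ with $\beta([-\pi,0])\subset U$. If the principal curvatures are
positive, every $\beta$ has this property. By Lemmas \ref{good} and \ref{filling},
$F_\beta$ is an embedded symplectic disc, and so $\lk(\gamma)=-1$ by \eqref{lk}.
The orbit is unknotted by Proposition \ref{unknot}.
\end{proof}

For index $4$ the same method gives a congruence.

\begin{proposition}\label{four}
If the principal curvatures of $\Sigma$ are positive and $\mu(\gamma)=4$, then
$\lk(\gamma)\equiv-1\pmod4$.
\end{proposition}
\begin{proof}
By Lemma \ref{filling}, all linear fillings are symplectic immersions. If $\A\le0$
on $V_0$, they are embedded by Lemma \ref{cross}. Otherwise fix $f^*\in V_0$ with
$\A(f^*)>0$. By Lemma \ref{index}, every $f\in V_0$ with $\A(f)>0$ satisfies
$\A(f,f^*)\ne0$.

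Consider a double point of $F_\beta$, with $u<u'$ as in the proof of Lemma
\ref{filling}. Lemma \ref{cross} gives the function $f_{1,0}$, which equals $1$ on
$[\beta(u),\beta(u')]$. Subtracting its mean gives an element of $V_0$ of positive
action. Hence $\A(f_{1,0},f^*)\ne0$, and we call the sign of this number the
\emph{type} of the double point. Let $d_\pm(\beta)$ be the algebraic number of
double points of type $\pm$, defined as a local degree of
$(z,z')\mapsto F_\beta(z)-F_\beta(z')$.

Put $\beta_s=\beta(\cdot+s)$ for $s\in[0,\pi]$. The double points of the family
$F_{\beta_s}$ form a compact set which avoids $\partial D$, and the type is locally
constant on it. So $d_\pm(\beta_s)$ does not depend on $s$. On the other hand,
$F_{\beta_\pi}(z)=F_\beta(-z)$. This reparametrization preserves intersection signs
and replaces $f_{1,0}$ by $f_{0,1}=1-f_{1,0}$, so it reverses the type. Thus
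$d_+=d_-$ and $\mathrm{tan}(F_\beta)$ is even. Now apply \eqref{lk}.
\end{proof}

\section{Knotted orbits of small Maslov index}

In this section we prove Theorems \ref{thm2} and \ref{thm3}. Both constructions
modify an ellipsoid near a torus knot. For coprime $2\le p<q$ and $r>0$ let
\[
H_0=\tfrac12(p\vert z_1\vert^2+q\vert z_2\vert^2),\qquad
\gamma_r(t)=(e^{ipt},re^{iqt})\qquad(t\in\R/2\pi\Z).
\]
The curve $\gamma_r$ is an orbit of $J\nabla H_0$, and it projects radially to a
$(p,q)$-torus knot. As in \cite[Section 4]{HH}, we trivialize $\xi$ by the
projections of $M$ and $JM$ along the Reeb field. Here $M=(-\overline N_2,\overline
N_1)$, and $N=(N_1,N_2)$ is the outer unit normal.

\begin{proof}[Proof of Theorem \ref{thm2}]
We flatten the ellipsoid along $\gamma_r$. Let $S_0$ be the Hessian of $H_0$. Let
$R_r(t)$ be the symmetric matrix whose kernel is spanned by $\gamma_r(t)$ and
$\gamma_r'(t)$ and which agrees with $S_0$, as a quadratic form, on the
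$S_0$-orthogonal complement of this plane. Then $0\le R_r\le S_0$. Put
$\tau=1-\epsilon/(2q)$.

On a tubular neighborhood of $\gamma_r$ define
$G(\gamma_r(t)+y)=\frac\tau2\langle R_r(t)y,y\rangle$ for $y\perp\gamma_r'(t)$.
Along $\gamma_r$ we have $G=0$ and $dG=0$, and the Hessian of $G$ is $\tau R_r$.
Choose a smooth function $\chi_0:\R\to[0,1]$ which equals $1$ on $(-\infty,-2]$ and
$0$ on $[-1,\infty)$. For small $\delta>0$ put
$\chi=\chi_0(\delta\log\vert y\vert)$. The first and second derivatives of $\chi$
are $O(\delta/\vert y\vert)$ and $O(\delta/\vert y\vert^2)$. So the Hessian of
$H_1=H_0-\chi G$ equals
\[
S_0-\chi\tau R_r(t)+O(\delta)+O(\vert y\vert)
\]
on the support of $\chi$, where $\vert y\vert\le e^{-1/\delta}$. It is positive
definite for small $\delta$. The level set $\Sigma$ of $H_1$ through $\gamma_r$
therefore has positive principal curvatures, and up to parametrization $\gamma_r$ is
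a Reeb orbit on $\Sigma$.

The linearized flow along $\gamma_r$ is $\zeta'=J(S_0-\tau R_r)\zeta$. Both
$\gamma_r$ and $\gamma_r'$ are solutions, so this flow preserves $\xi$. As $r\to0$,
the matrix $S_0-\tau R_r$ converges uniformly to
$\mathrm{diag}(p,\epsilon/2)$ acting on $\C^2$. Moreover $\xi$ converges to
$\{0\}\times\C$, and $M$ converges to $(0,e^{-ipt})$. In the limit, every vector
makes $p+\epsilon/2$ turns relative to $M$. Hence $I\subset(p,p+\epsilon)$ for small
$r$, which gives $\mu=2p+1$ and $\rho<p+\epsilon$.
\end{proof}

For Theorem \ref{thm3} we give up convexity and twist the flow backwards near the
knot. Local twists of periodic Reeb flows were used in \cite{ABHS} to construct
dynamically convex contact forms of large systolic ratio.

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $q=p+1$ and $\Sigma_0=\{\vert z_1\vert^2+\frac qp\vert z_2\vert^2=1\}$. For
large $p$ this ellipsoid is $C^1$-close to $S^3$. Its Reeb flow is a circle action of
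period $T$ whose free orbits are $(p,q)$-torus knots. The computation above with
$\tau=0$ shows that along these orbits every vector makes $n=p+q$ turns.

By Darboux's theorem on the orbit space, a free orbit $\gamma$ has an invariant
neighborhood $\R/T\Z\times\{s<s_0\}$ on which $\lambda=d\theta+s\,d\varphi$. Here
$(\sqrt{2s},\varphi)$ are polar coordinates on a disc. The Cartesian frame of the
disc is invariant under the flow. So it makes $n$ turns relative to the global
trivialization when $\theta$ increases by $T$.

Choose a smooth function $b$ on $[0,\infty)$ which vanishes on $[1,\infty)$ and
satisfies $0\le-Tb'/2\pi\le n-\frac32$, with equality on the right at $0$. For small
$\delta$ put $g=1-\delta\,b(s/\delta)$ on the neighborhood and $g=1$ elsewhere. The
form $g\lambda$ is the contact form of
$\Sigma=\{\sqrt{g(x)}\,x\mid x\in\Sigma_0\}$. Since $g-1=O(\delta)$ and
$dg=O(\sqrt\delta)$, the hypersurface $\Sigma$ is $C^1$-close to $\Sigma_0$.

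On the neighborhood, the new Reeb field is a positive multiple of
$(g+sg')\partial_\theta-g'\partial_\varphi$. When $\theta$ increases by $T$, the
angle $\varphi$ makes $-\kappa(s)$ turns, where
\[
\kappa(s)=\frac{Tg'}{2\pi(g+sg')}=-\frac T{2\pi}\,b'(s/\delta)+O(\delta).
\]
For small $\delta$ we have $n-\kappa(s)>1$ for all $s$. Along $\gamma$, every vector
makes $n-\kappa(0)=\frac32+O(\delta)$ turns. So $\gamma$ is a knotted orbit of index
$3$, and its iterates have larger index.

Any other periodic orbit or iterate in the neighborhood lies on a torus $\{s=s_1\}$
and winds some number $m\ge1$ of times in the $\theta$-direction. Along it the
invariant vector field $\partial_\varphi$ makes $m(n-\kappa(s_1))$ turns. This is an
integer greater than $1$, so $2\le\max I$ and the index is at least $3$. The orbits
outside of the neighborhood are those of the ellipsoid. Hence $\Sigma$ is
dynamically convex.

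A symplectomorphism of compact domains maps Reeb orbits on the boundary to Reeb
orbits, up to parametrization. It preserves their Maslov indices and whether they
are knotted. By Theorem \ref{thm1}, the domain bounded by $\Sigma$ is not
symplectomorphic to a convex body.
\end{proof}

\end{document}
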